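\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=black]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ran}{\operatorname{Ran}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{remark*}{Remark}
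\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\title[Directional limits and hyperbolic Harper operators]{Directional limits of Green functions and the hyperbolic Ten Martini problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study periodic tight-binding operators in a constant magnetic field on hyperbolic lattices. On the Euclidean square lattice the Harper operator has Cantor spectrum for every irrational flux. The discrete hyperbolic Ten Martini problem asks whether this also happens in negative curvature.

We show that it does not. On every regular hyperbolic tessellation the Harper operator has finitely many spectral gaps. Their number and their Hall conductances are bounded independently of the flux. For an arbitrary periodic magnetic operator of finite range the gaps can accumulate at only finitely many energies, so the spectrum is never a Cantor set.

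The proofs use directional limits of the Green function, an analog of the directional carriers of matrix-valued Aleksandrov--Clark measures.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In 1976 D.~Hofstadter \cite{Ho} plotted the spectrum of the Harper operator
\begin{equation}\label{e-Harper}
(Hv)(x)=\sum_{y\sim x}h(x,y)v(y)
\end{equation}
on the square lattice as a function of the magnetic flux $\theta$. Here the coefficients $h(x,y)=\overline{h(y,x)}$ are unimodular, and their product around each face is $e^{2\pi i\theta}$. The picture is a fractal. That the spectrum is a Cantor set for every irrational $\theta$, also when horizontal and vertical edges carry different weights, became known as the Ten Martini problem. Its solution was completed by A.~Avila and S.~Jitomirskaya \cite{AJ}.

Formula \eqref{e-Harper} makes sense on any tessellation, and T.~Sunada \cite{Su} introduced such operators on general periodic graphs. A.~Carey, K.~Hannabuss, V.~Mathai and P.~McCann \cite{CHMM} used them on Cayley graphs of surface groups to model the quantum Hall effect on the hyperbolic plane. M.~Marcolli and V.~Mathai \cite{MM} extended the theory to cocompact Fuchsian groups. Following the approach of J.~Br\"uning and T.~Sunada \cite{BS}, these authors deduced from $K$-theory that for \emph{rational} flux there are finitely many gaps. The bound grows with the denominator of the flux. For irrational flux the possible gap labels are dense, and the occurrence of spectra of Cantor type was posed in \cite{CHMM,MM} as a generalized Ten Martini problem.

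Numerical work of A.~Stegmaier, L.~Upreti, R.~Thomale and I.~Boettcher \cite{SUTB} indicates that the hyperbolic butterflies are not fractal. Recent rigorous results concern the regularity of spectral measures, see \cite{Bo}, and the absence of $\ell^2$ eigenfunctions on regular hyperbolic tilings, see \cite{Na}. Regularity of this kind does not limit the number of gaps. As far as we know, the rational case is the only one in which that number has been bounded.

In this paper we answer the question for Harper operators. By Theorem \ref{t-Harper}, on each regular hyperbolic tessellation the number of gaps is bounded by a constant that does not depend on the flux. Edge weights and small periodic perturbations are allowed. Theorem \ref{t-general} treats arbitrary periodic magnetic operators of finite range, with matrix coefficients. It says that their gaps are locally finite outside a finite set of energies, and so none of these operators has Cantor spectrum.

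Two cases of the problem remain. If ``Cantor type'' is taken to mean only that there are infinitely many gaps, then we exclude it for the operators of Theorem \ref{t-Harper}, but for general operators we do not rule out accumulation at the finitely many exceptional energies. We also do not treat differential operators.

The main idea comes from the work of C.~Liaw, R.~T.~W.~Martin and S.~Treil on matrix-valued Aleksandrov--Clark measures \cite[Section 4]{LMT}. They divide a matrix-valued Cauchy transform by a scalar that measures its blow-up. The limiting directions solve a homogeneous equation, and they satisfy an orthogonality relation, the vector mutual singularity. We apply this scheme to the Green function, which is the Cauchy transform of the matrix-valued spectral measure, along a sequence of gaps.

In Section \ref{s-index} we bound the Hall conductance of a gap by a weighted norm of the Green function. So, if there are many gaps, this norm must blow up. In Section \ref{s-limit} we construct the directional limit and prove its orthogonality relation. Section \ref{s-stream} turns the relation into a stream function for the current and shows that this function takes values in operators of finite rank. For Harper operators such a function cannot exist (Section \ref{s-Harper}). In general it exists only at critical values of a finite-dimensional algebraic problem (Section \ref{s-general}).

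\section{Preliminaries}\label{s-prelim}

\subsection{Periodic magnetic operators}\label{ss-periodic}
Let $\cT$ be the tessellation of the Poincar\'e disc $\D$ by regular $p$-gons, $q$ at each vertex, where $(p-2)(q-2)>4$. Let $X$ be its set of vertices, with the graph distance. We assume that a face $F_0$ is centered at $0$. Fix a vertex $o$ of $F_0$ and put $\rho(x):=\dist(o,x)$.

Throughout, $\Gamma$ is a group of orientation preserving isometries that preserves $\cT$ and is transitive both on vertices and on faces. The group of all orientation preserving symmetries of $\cT$ is an example. Another one, for $p=q=4g$ with $g\ge2$, is the surface group
\[
\Gamma_g=\langle a_1,\dots,a_{2g}\mid r\rangle,\qquad r=[a_1,a_2]\cdots[a_{2g-1},a_{2g}].
\]
In this case $\cT$ is the Cayley complex, and we orient it so that the boundary of $F_0$, read counterclockwise from $o$, spells $r$.

We work in $\ell^2(X;\C^d)$. Let $\iota_x$ be the embedding of $\C^d$ at the vertex $x$, and let $\chi_R$ be the projection onto functions supported in $\{\rho\le R\}$. The Hilbert--Schmidt norm is denoted by $\|\cdot\|_2$.

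\begin{defn}
\emph{Magnetic translations} are unitary operators $T_\gamma$, $\gamma\in\Gamma$, such that $T_\gamma\iota_x\in\T\,\iota_{\gamma x}$ and $T_\gamma T_{\gamma'}\in\T\, T_{\gamma\gamma'}$. A bounded self-adjoint operator $H$ is \emph{periodic of range $\ell$} if it commutes with a family of magnetic translations and $\iota_x^*H\iota_y=0$ whenever $\dist(x,y)>\ell$. A \emph{gap} of $H$ is a bounded component of $\R\setminus\sigma(H)$.
\end{defn}

Unless stated otherwise, constants $C$ depend only on $\cT$, $\Gamma$, $d$, $\ell$ and a bound for $\|H\|$. They never depend on the magnetic translations.

\begin{remark}\label{r-reduction}
Suppose a cocompact Fuchsian group acts on a locally finite graph with finite stabilizers and finitely many orbits, and that magnetic translations on the graph are given. The group has a subgroup of finite index isomorphic to some $\Gamma_g$, and this subgroup acts freely, say with $d$ orbits of vertices. Let $\iota$ be the embedding of the functions on a set of representatives. The maps $\iota_\gamma:=T_\gamma\iota$ identify the $\ell^2$ space of the graph with $\ell^2(\Gamma_g;\C^d)$. So the case $\Gamma=\Gamma_g$ with arbitrary $d$ and $\ell$ covers all periodic magnetic operators of finite range on hyperbolic lattices.
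\end{remark}

\subsection{Cochains and currents}\label{ss-currents}
A \emph{cochain} is a real function $\phi$ on oriented edges that changes sign with the orientation. We write $\phi(\omega)$ for its sum along a path $\omega$. The cochain $\delta_e$ equals $1$ on $e$ and vanishes off $e$ and its reverse.

Let $H$ be periodic of range $\ell$. For a shortest path $\omega$ from $x$ to $y$, possibly of length zero, put
\[
B_\omega:=\frac{1}{n(x,y)}\,\iota_y\iota_y^*H\iota_x\iota_x^*,
\]
where $n(x,y)$ is the number of shortest paths from $x$ to $y$. Then $H=\sum_\omega B_\omega$ and $T_\gamma B_\omega T_\gamma^*=B_{\gamma\omega}$. Reversing $\omega$ replaces $B_\omega$ by its adjoint. The \emph{current} of a bounded cochain $\phi$ is the self-adjoint operator
\[
J(\phi):=\sum_\omega i\phi(\omega)B_\omega .
\]
Clearly, for bounded real functions $f$ on $X$,
\begin{equation}\label{e-J}
\|J(\phi)\|\le C\sup|\phi|,\qquad T_\gamma J(\phi)T_\gamma^*=J(\gamma\phi),\qquad J(df)=i[f,H].
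\end{equation}

For a face $F$ with center $c$, let $2\pi\vartheta_F(e)$ be the increment along $e$ of the argument of $(z-c)/(1-\bar cz)$. Then $\gamma\vartheta_F=\vartheta_{\gamma F}$. If faces are oriented counterclockwise, $\vartheta_F(\partial F')$ equals $1$ for $F'=F$ and $0$ otherwise.

An edge at hyperbolic distance $t$ from $c$ subtends an angle $O(e^{-t})$ at $c$. The hyperbolic and the graph distances are comparable, so for some $c_0\in(0,1]$ every $\phi=\vartheta_F$ satisfies
\begin{equation}\label{e-decay}
|\phi(e)|\le C_\phi\, e^{-c_0\rho(e)} .
\end{equation}
Here $\rho(e)$ is the smaller of the values of $\rho$ at the ends of $e$. We fix $c_0$, and call a cochain \emph{decaying} if it satisfies \eqref{e-decay}. If $df$ is decaying, then summation along shortest paths from $o$ shows that $f$ is bounded.

\subsection{Two consequences of negative curvature}
The group $\Gamma$ acts on $X$ with finite stabilizers, so $\ell^2(X)$ and $\ell^2(X\times X)$ embed into multiples of its regular representation. The first fact that we need is the rapid decay property of hyperbolic groups, see \cite{Jo,dlH}.

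\begin{thm}\label{t-RD}
There exist $C$ and $\kappa\ge1$ such that for every function $b$ on $\Gamma$ supported in $\{\gamma:\rho(\gamma o)\le R\}$ and every $m\in\ell^2(X)$
\[
\Bigl\|\sum_\gamma b(\gamma)\,m(\gamma^{-1}\,\cdot\,)\Bigr\|\le C(1+R)^{\kappa-1}\|b\|_{\ell^2}\|m\| .
\]
\end{thm}

The second one is a Poincar\'e inequality for operators. Fix a finite generating set $\Sigma$ of $\Gamma$.

\begin{lemma}\label{l-Poincare}
Every Hilbert--Schmidt operator $B$ on $\ell^2(X;\C^d)$ satisfies
\[
\|B\|_2^2\le C\sum_{s\in\Sigma}\|[T_s,B]\|_2^2 .
\]
\end{lemma}

\begin{proof}
Put $b(x,y):=\|\iota_x^*B\iota_y\|_2$. Then $\|B\|_2=\|b\|$, and the triangle inequality gives $\|T_sBT_s^*-B\|_2\ge\|sb-b\|$, with norms taken in $\ell^2(X\times X)$. Since $\Gamma$ is not amenable, Kesten's theorem \cite{Ke} gives $\|b\|^2\le C\sum_s\|sb-b\|^2$.
\end{proof}

\subsection{The index of a gap}
Regard the vertices as points of $\D$, and let $u$ be the multiplication by $x/|x|$. It commutes with $H$ modulo compact operators. So it also commutes modulo compact operators with $P_E:=\mathbf 1_{(-\infty,E)}(H)$ for $E\in\R\setminus\sigma(H)$. The Fredholm index
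\[
\Ind(H,E):=\Ind\,(P_EuP_E+I-P_E)
\]
depends only on the gap containing $E$. Up to normalization it is the Hall conductance, see \cite{CHMM}.

Let $\Gamma'\subset\Gamma$ be a torsion free subgroup of finite index, so that $\D/\Gamma'$ is a closed surface of some genus $g\ge2$. As in Remark \ref{r-reduction}, write $\ell^2(X;\C^d)=\ell^2(\Gamma';\C^L)$. Then $H$ and $P_E$ are $L\times L$ matrices over a reduced twisted group $C^*$-algebra $\cA$ of $\Gamma'$. Namely, $\cA$ is the norm closure of the finite range operators on $\ell^2(\Gamma')$ that commute with the magnetic translations. It has a faithful trace $\tau(a)=\langle a\delta_1,\delta_1\rangle$. The following result is the twisted Baum--Connes isomorphism for surface groups, see \cite{CHMM}.

\begin{thm}\label{t-K}
The group $K_0(\cA)$ is isomorphic to $K_0(\D/\Gamma')\cong\Z^2$. The class $[1]$ corresponds to the class of a point, and so it is a member of a basis.
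\end{thm}

The next proposition is a form of the gap labelling of \cite{CHMM,MM}. We include a proof, since we need it uniformly in the flux.

\begin{prop}\label{p-label}
At most $L$ gaps of $H$ have the same index. Here $L$ depends only on $\cT$, $\Gamma$ and $d$.
\end{prop}

\begin{proof}
Let $u'$ be the multiplication by $\gamma o/|\gamma o|$ on $\ell^2(\Gamma')$. Then $u-u'\otimes I$ is compact, and $P\mapsto\Ind(Pu'P+I-P)$ defines a homomorphism $K_0(\cA)\to\Z$ that vanishes on $[1]$. It is enough to show that this homomorphism is not zero. Indeed, its kernel is then $\Z[1]$ by Theorem \ref{t-K}. So for gaps with equal indices the numbers $(\tau\otimes\tr)(P_E)$ differ by integers. These numbers lie in $(0,L)$, and they are different for different gaps because $\tau$ is faithful.

The magnetic translations by standard generators of $\Gamma'$ define a representation $\lambda$ of the free group on $\ell^2(\Gamma')$, with $\lambda(r)=\zeta I$ for some $\zeta\in\T$. Let $A^2_s$ be the Bergman space on $\D$ with the weight $(1-|z|^2)^{s-2}$. The unitary operators $f\mapsto(f\circ\gamma^{-1})\,((\gamma^{-1})')^{s/2}$, taken for the same generators, define a representation $\pi_s$ of the free group. The Euler number of the surface is $2-2g$, so $\pi_s(r)=e^{\pm2\pi is(g-1)}I$. Choose $s>2$ such that $\pi_s(r)=\zeta I$.

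Choose $z_1,\dots,z_m\in\D$ whose $\Gamma'$-orbits together are dense enough to form a sampling set for $A^2_s$, see \cite{Se}. Let $k_j$ be the normalized reproducing kernel at $z_j$. Define $V:A^2_s\to\ell^2(\Gamma';\C^m)$ by
\[
Vf:=\sum_{\gamma\in\Gamma'}\sum_{j=1}^m\langle f,\pi_s(\tilde\gamma)k_j\rangle\,\lambda(\tilde\gamma)\delta_1\otimes \mathbf e_j ,
\]
where $\tilde\gamma$ is a word representing $\gamma$. The terms do not depend on the choice of the word. By the sampling property $V$ is bounded and bounded below, and it intertwines $\pi_s$ with $\lambda$. The entries of $VV^*$ decay like $e^{-st/2}$ in the hyperbolic distance $t$, so they are summable along each row. Therefore $VV^*$, and with it the projection $P$ onto $\ran V$, is a matrix over $\cA$.

Let $Z$ be the multiplication by the numbers $\gamma z_j$. Then $V(zf)=ZVf$, and $Z-u'\otimes I$ is compact. Thus the index of $Pu'P$ on $\ran P$ equals the index of the multiplication by $z$ on $A^2_s$, which is $-1$.
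\end{proof}

\section{The index is controlled by the Green function}\label{s-index}

For $\alpha>0$ let $W_\alpha$ be the multiplication by $e^{-\alpha\rho}$. For an invertible periodic operator $H$ with the Green function $G=H^{-1}$ we put
\[
M(H,\alpha):=\|W_\alpha G\iota_o\|_2 .
\]
This is a continuous, positive, non-increasing and bounded function of $\alpha$. Fix $\alpha_*:=c_0/8$.

\begin{thm}\label{t-index}
There exist $C$ and $m$ such that for every periodic operator $H$ of range $\ell$ and every $E$ in a gap of $H$
\[
|\Ind(H,E)|\le C\,M(H-E,\alpha_*)^m .
\]
\end{thm}

\begin{remark*}
The width of the gap does not enter this estimate. The proof uses Laughlin's flux insertion \cite{La}; for its relation to the index see \cite{DS}. The feature of the hyperbolic plane that we exploit is that the vector potential of a flux tube decays exponentially.
\end{remark*}

\begin{lemma}\label{l-weights}
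Let $H$ be periodic and invertible. For $0<\alpha\le1$ and $R\ge0$
\begin{align}
\|W_\alpha G\chi_R\|&\le C(1+R)^{\kappa-1}e^{\alpha R}M(H,\alpha),\label{e-ball}\\
\|W_\alpha GW_\alpha\|&\le C\alpha^{-\kappa}M(H,\alpha/2).\label{e-WGW}
\end{align}
\end{lemma}

\begin{proof}
Put $m(y):=e^{-\alpha\rho(y)}\|\iota_y^*G\iota_o\|_2$, so that $\|m\|=M(H,\alpha)$. For each $x$ choose $\gamma_x\in\Gamma$ with $\gamma_xo=x$. If $\rho(x)\le R$, then $\rho(\gamma_x^{-1}y)=\dist(x,y)\le\rho(y)+R$. By periodicity, for $v=\chi_Rv$ we get
\[
\|(W_\alpha Gv)(y)\|\le e^{\alpha R}\sum_x\|v(x)\|\,m(\gamma_x^{-1}y),
\]
and \eqref{e-ball} follows from Theorem \ref{t-RD}. Next,
\[
\|W_\alpha GW_\alpha\|\le\sum_{R\ge0}e^{-\alpha R}\|W_{\alpha/2}G\chi_R\| ,
\]
so \eqref{e-ball} with $\alpha/2$ in place of $\alpha$ gives \eqref{e-WGW}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-index}]
Replacing $H$ by $H-E$ we can assume that $E=0$. For $t\in\C$ define
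\[
H_t:=\sum_\omega e^{2\pi it\vartheta_{F_0}(\omega)}B_\omega .
\]
This is an entire function of $t$, self-adjoint for real $t$, with $H_0=H$ and $H_1=uHu^*$.

Let $W:=W_{2\alpha_*}$ and write $H_t-H=WY_tW$. By \eqref{e-decay}, for $|t|\le2$ the operator $Y_t$ has range $\ell$, and its entries in the row $x$ are bounded by $Ce^{-c_0\rho(x)/2}$. Fix an integer $m$ with $mc_0/2>\log q$. Then $Y_t$ is an entire function with values in the Schatten class $\mathfrak S_m$, and its $\mathfrak S_m$ norm is at most $C$ for $|t|\le2$.

Put $K_t:=Y_tWGW$. Since $H_t=(I+WY_tWG)H$, the kernels of $H_t$ and of $I+K_t$ have the same dimension. The regularized determinant $D(t):=\det_m(I+K_t)$ is entire, it vanishes at $t$ to order at least $\dim\ker(I+K_t)$, and
\[
D(0)=1,\qquad \log|D(t)|\le C\|WGW\|^m\quad\text{for }|t|\le2,
\]
see \cite[Chapter 9]{Si}. Jensen's formula and \eqref{e-WGW} give
\begin{equation}\label{e-crossings}
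\sum_{0\le t\le1}\dim\ker H_t\le C\,M(H,\alpha_*)^m .
\end{equation}

For $t\in[0,1]$ with $\ker H_t=\{0\}$ let $Q_t:=\mathbf 1_{(-\infty,0)}(H_t)$. The operator $H_t-H$ is compact, so $Q_t-Q_0$ is compact, and the index of the pair $(Q_t,Q_0)$ is defined, see \cite{ASS}. This index is locally constant in $t$.

If $\ker H_{t_0}\ne\{0\}$, take $\e>0$ such that $\sigma(H_{t_0})\cap[-\e,\e]=\{0\}$. For $t$ near $t_0$ the projection $\mathbf 1_{(-\infty,-\e)}(H_t)$ is norm continuous, and $Q_t$ exceeds it by a projection of rank at most $\dim\ker H_{t_0}$. So the index of the pair jumps at $t_0$ by at most $\dim\ker H_{t_0}$.

Finally, the index of the pair $(Q_1,Q_0)=(uQ_0u^*,Q_0)$ equals $\pm\Ind(H,0)$, see \cite{ASS}. The theorem now follows from \eqref{e-crossings}.
\end{proof}

\section{Directional limits and the orthogonality relation}\label{s-limit}

In this section and in the next one, $H_n$ is a bounded sequence of invertible periodic operators of range $\ell$, with magnetic translations $T_{n,\gamma}$, such that
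\begin{equation}\label{e-blowup}
M(H_n,\alpha_*)\longrightarrow\infty .
\end{equation}
Passing to a subsequence, we assume that all matrix entries of $H_n$ and of $T_{n,\gamma}$ converge. The limits define a periodic operator $H$ and its magnetic translations $T_\gamma$. The currents of $H_n$ and of $H$ are denoted by $J_n$ and $J$.

Let $\Psi$ be a linear map from the finitely supported functions $X\to\C^d$ to a Hilbert space. If $B=\chi_RB\chi_R$ for some $R$, we write $\Psi B\Psi^*$ for the finite rank operator $(\Psi\chi_R)B(\Psi\chi_R)^*$. For a cochain $\phi$, let $\phi^R$ be its part carried by the edges with $\rho(e)=R$.

\begin{prop}\label{p-limit}
There exist a Hilbert space $\cH$, a projective unitary representation $\pi$ of $\Gamma$ on $\cH$, and a linear map $\Psi$ from finitely supported functions to $\cH$, with the following properties.
\begin{enumerate}
\item $\|\Psi\iota_o\|_2=1$, $\ \Psi H=0$, and $\Psi T_\gamma=\pi(\gamma)\Psi$.
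\item Every finite rank operator $B$ on $\cH$ satisfies
\[
\|B\|_2^2\le C\sum_{s\in\Sigma}\|[\pi(s),B]\|_2^2 .
\]
\item For every decaying cochain $\phi$ the series
\[
\cJ(\phi):=\sum_{R\ge0}\Psi J(\phi^R)\Psi^*
\]
converges in norm, and $\pi(\gamma)\cJ(\phi)\pi(\gamma)^*=\cJ(\gamma\phi)$.
\item If $df$ is decaying, then $\cJ(df)=0$.
\end{enumerate}
\end{prop}

\begin{defn}
We call $(\cH,\pi,\Psi)$ a \emph{directional limit} of the sequence $H_n$.
\end{defn}

\begin{remark*}
Statements (i) and (iv) play the roles of Proposition 4.1 and Corollary 4.6 of \cite{LMT}. There, the limiting directions for two parameters are orthogonal with respect to a form built from the difference of the parameters. Here we compare $H$ with $e^{itf}He^{-itf}$ for infinitesimal $t$, and the form is $i[f,H]$.
\end{remark*}

\begin{proof}[Proof of Proposition \ref{p-limit}]
First we choose the normalization. The weights have to flatten out, so that the limit is unitarily equivariant. They also have to be chosen so that the right hand side of \eqref{e-WGW} stays under control.

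Put $\beta_n:=M(H_n,\alpha_*)^{-1/(2\kappa)}$. By \eqref{e-blowup} we have $\beta_n\to0$, and we can assume that $\beta_n\le\alpha_*$. Let $\alpha_n$ be a point where the function $\alpha^\kappa M(H_n,\alpha)$ attains its maximum on $(0,\beta_n]$. Write
\[
G_n:=H_n^{-1},\qquad W_n:=W_{\alpha_n},\qquad M_n:=M(H_n,\alpha_n).
\]
Comparing the maximum with the values at $\beta_n$ and at $\alpha_n/2$, we see that
\[
\alpha_n^\kappa M_n\ge M(H_n,\alpha_*)^{1/2},\qquad M(H_n,\alpha_n/2)\le2^\kappa M_n .
\]
So $\alpha_n\to0$, $M_n\to\infty$, and by \eqref{e-WGW}
\begin{equation}\label{e-small}
\frac{\|W_nG_nW_n\|}{M_n^2}\le\frac{C}{\alpha_n^\kappa M_n}\longrightarrow0 .
\end{equation}
Define $\Psi_n:=W_nG_n/M_n$. Then $\|\Psi_n\iota_o\|_2=1$, and by \eqref{e-ball}
\begin{equation}\label{e-Psin}
\|\Psi_n\chi_R\|\le C(1+R)^{\kappa-1}e^{\alpha_nR}.
\end{equation}

Fix a free ultrafilter on $\mathbb N$, and let $\cH$ be the corresponding ultrapower of $\ell^2(X;\C^d)$. Thus vectors of $\cH$ are represented by bounded sequences, and inner products are limits along the ultrafilter. Let $\pi(\gamma)$ be given by the sequence $T_{n,\gamma}$. For finitely supported $v$, let $\Psi v$ be given by the sequence $\Psi_nv$.

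Clearly $\|\Psi\iota_o\|_2=1$. Since $\Psi_nH_n=W_n/M_n\to0$, we get from \eqref{e-Psin} that $\Psi H=0$. Further, $T_{n,\gamma}\Psi_n=\varphi_n\Psi_nT_{n,\gamma}$, where
\[
\varphi_n(x)=\exp\bigl(\alpha_n(\rho(x)-\rho(\gamma^{-1}x))\bigr).
\]
We have $|\rho(x)-\rho(\gamma^{-1}x)|\le\rho(\gamma o)$, so $\varphi_n\to1$ uniformly. This proves (i).

A finite rank operator on $\cH$ is a finite sum $\sum\xi_j\eta_j^*$. Both sides of the inequality in (ii) are polynomials in the inner products of the vectors $\xi_j$, $\eta_j$, $\pi(s)\xi_j$, $\pi(s)\eta_j$. So (ii) follows by applying Lemma \ref{l-Poincare} to representing sequences.

Let $\phi$ be decaying. The operator $J_n(\phi^R)$ is supported in $\{\rho\le R+\ell\}$. By \eqref{e-J} and \eqref{e-Psin}, for all sufficiently large $n$ and for all $R$
\begin{equation}\label{e-tail}
\|\Psi_nJ_n(\phi^R)\Psi_n^*\|\le Ce^{c_0R/4}\sup|\phi^R| .
\end{equation}
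The operator $\Psi J(\phi^R)\Psi^*$ is represented by the sequence $\Psi_nJ_n(\phi^R)\Psi_n^*$, so it obeys the same bound. Therefore the series in (iii) converges, and
\[
\|\cJ(\phi)\|\le C\sup_e e^{c_0\rho(e)/2}|\phi(e)| .
\]
Equivariance holds for finitely supported cochains by (i) and \eqref{e-J}. The last estimate extends it to all decaying cochains.

Since \eqref{e-tail} is uniform in $n$, the operator $\cJ(\phi)$ is represented by the sequence $\Psi_nJ_n(\phi)\Psi_n^*$. If $\phi=df$, then $f$ is bounded, and
\[
\Psi_nJ_n(df)\Psi_n^*=\frac{i\,W_nG_n[f,H_n]G_nW_n}{M_n^2}=\frac{i\,[W_nG_nW_n,f]}{M_n^2}.
\]
The right hand side tends to $0$ by \eqref{e-small}, which proves (iv).
\end{proof}

\section{The stream function}\label{s-stream}

Let $(\cH,\pi,\Psi)$ be a directional limit. For an operator $B$ on $\cH$ we write $\gamma\cdot B:=\pi(\gamma)B\pi(\gamma)^*$. We now show that the current through an edge is the jump of a function on faces.

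\begin{thm}\label{t-stream}
There are self-adjoint operators $\Lambda_F$ on $\cH$, indexed by the faces of $\cT$, such that
\begin{enumerate}
\item $\Lambda_{\gamma F}=\gamma\cdot\Lambda_F$;
\item $\Lambda_F-\Lambda_{F'}=\Psi J(\delta_e)\Psi^*$, if $F$ lies to the left and $F'$ to the right of the oriented edge $e$;
\item $\rank\Lambda_F\le k_0$, where $k_0<\infty$ depends only on $\cT$, $\Gamma$, $d$ and $\ell$.
\end{enumerate}
\end{thm}

\begin{lemma}\label{l-rank}
Let $\Lambda$ be a compact self-adjoint operator on $\cH$ such that $\rank[\pi(s),\Lambda]\le k$ for all $s\in\Sigma$. Then $\rank\Lambda\le Ck$, where $C$ depends only on $\Gamma$ and $\Sigma$.
\end{lemma}

\begin{proof}
For $\e>0$ let $B:=I-\e(\Lambda^2+\e)^{-1}$. The commutator
\[
[\pi(s),B]=\e(\Lambda^2+\e)^{-1}[\pi(s),\Lambda^2](\Lambda^2+\e)^{-1}
\]
has rank at most $2k$. Its norm is at most $1$, because $0\le B\le I$. So $\|[\pi(s),B]\|_2^2\le2k$.

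The operator $\Phi:=(B-\frac12)_+$ has finite rank. Take an orthonormal basis of eigenvectors of $B$, with eigenvalues $b_j$. In this basis the entries of $[\pi(s),B]$ are the entries of $\pi(s)$ multiplied by $b_j-b_i$, and similarly for $\Phi$. The function $(b-\frac12)_+$ is $1$-Lipschitz, so $\|[\pi(s),\Phi]\|_2^2\le2k$.

By Proposition \ref{p-limit}(ii) we get $\|\Phi\|_2^2\le Ck$. It remains to notice that $\|\Phi\|_2^2$ increases to $\frac14\rank\Lambda$ as $\e$ decreases to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-stream}]
Put $\Lambda_F:=\cJ(\vartheta_F)$. By Proposition \ref{p-limit}(iii) these operators are compact and self-adjoint, and they satisfy (i).

Let $e$, $F$, $F'$ be as in (ii). The cochain $\vartheta_F-\vartheta_{F'}-\delta_e$ is decaying, and its sum around every face is zero. The disc is simply connected, so this cochain equals $df$ for some $f$. Now (ii) follows from the orthogonality relation $\cJ(df)=0$.

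The rank of $J(\delta_e)$ is bounded in terms of $q$, $d$ and $\ell$. For $s\in\Sigma$ join $F_0$ to $sF_0$ by a chain of adjacent faces. By (i) and (ii), the rank of $s\cdot\Lambda_{F_0}-\Lambda_{F_0}$ is bounded in terms of $\cT$, $\Gamma$, $d$ and $\ell$. Lemma \ref{l-rank} gives (iii) for $F_0$, and by (i) it holds for all faces.
\end{proof}

\section{Finite band structure of Harper operators}\label{s-Harper}

In this section $d=1$.

\begin{defn}
Let $A\ge1$. A \emph{Harper operator with weights in $[A^{-1},A]$} is an operator \eqref{e-Harper} on $\ell^2(X)$, with $h(y,x)=\overline{h(x,y)}$, such that
\begin{enumerate}
\item the function $|h|$ is $\Gamma$-invariant and takes values in $[A^{-1},A]$;
\item the counterclockwise product of $h/|h|$ around a face is the same number $e^{2\pi i\theta}$ for all faces.
\end{enumerate}
\end{defn}

For $A=1$ we get the usual Harper operator of $\cT$. For $\Gamma=\Gamma_g$ each generator can have its own weight, which is the analog of the coupling constant of the almost Mathieu operator.

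A Harper operator is periodic. Indeed, for $\gamma\in\Gamma$ the ratio of $h$ and its translate by $\gamma$ is unimodular and has product $1$ around every face. So it can be removed by a gauge transformation, and this gives an operator $T_\gamma$ commuting with $H$. Since the graph is connected, $T_\gamma$ is unique up to a constant factor, and therefore $T_\gamma T_{\gamma'}\in\T\,T_{\gamma\gamma'}$.

\begin{thm}\label{t-Harper}
Let $A\ge1$ and $\ell\ge1$. There exist $N<\infty$ and $\e>0$, depending only on $\cT$, $\Gamma$, $A$ and $\ell$, with the following property. Let $H$ be a Harper operator with weights in $[A^{-1},A]$ and with an arbitrary flux $\theta\in\R$. Let $V$ be periodic of range $\ell$, with the same magnetic translations, and let $\|V\|\le\e$. Then
\begin{enumerate}
\item the index of every gap of $H+V$ is at most $N$ in absolute value;
\item $H+V$ has at most $N$ gaps.
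\end{enumerate}
\end{thm}

\begin{remark*}
The bound is uniform in $\theta$, so the theorem improves on \cite{CHMM,MM} for rational fluxes as well.
\end{remark*}

\begin{proof}
By Theorem \ref{t-index} and Proposition \ref{p-label}, it is enough to find $\e>0$ such that $M(H+V-E,\alpha_*)$ is bounded uniformly in $H$, in $V$, and in the points $E$ of the gaps. Suppose there is no such $\e$. Then we get a bounded sequence $H_n$ satisfying \eqref{e-blowup}, whose limit differs from a Harper operator with weights in $[A^{-1},A]$ by a multiple of the identity.

Take a directional limit of this sequence and the operators $\Lambda_F$ from Theorem \ref{t-stream}. The vectors $\psi_x:=\Psi\delta_x$ have norm $1$, and $\pi(\gamma)\psi_x\in\T\,\psi_{\gamma x}$. For an edge from $x$ to $y$, with the left face $F$ and the right face $F'$, we have
\begin{equation}\label{e-jump}
\Lambda_F-\Lambda_{F'}=i\bigl(h\,\psi_y\psi_x^*-\bar h\,\psi_x\psi_y^*\bigr),\qquad h=h(y,x)\ne0 .
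\end{equation}
All the spaces $R_F:=\ran\Lambda_F$ have the same finite dimension $k$, because $\Gamma$ is transitive on faces. We will find a non-zero finite-dimensional subspace that is invariant under $\pi$. The projection onto it will contradict Proposition \ref{p-limit}(ii).

Fix a vertex $x$, and let $Q$ be the projection onto the orthogonal complement of $\psi_x$. By \eqref{e-jump}, the operator $Q\Lambda_FQ$ is the same for all faces $F$ containing $x$. Its rank equals $k$ if and only if $Q$ is injective on $R_F$, that is, if and only if $\psi_x\notin R_F$. Since $\Gamma$ is transitive on vertices, only two cases are possible.

Suppose first that $\psi_x\in R_F$ whenever $x\in F$. Then \eqref{e-jump} gives $R_{F'}\subset R_F$ for adjacent faces. So $R_F$ does not depend on $F$, and it is the required subspace.

Suppose now that $\psi_x\notin R_F$ whenever $x\in F$. Then the spaces
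\[
S(x,F):=R_F+\C\psi_x,\qquad x\in F,
\]
have dimension $k+1$. Let $x$, $y$, $F$, $F'$ be as in \eqref{e-jump}. If $\psi_x$ and $\psi_y$ were linearly independent modulo $R_F$, the right hand side of \eqref{e-jump} would be a self-adjoint operator of rank $2$ whose range meets $R_F$ only at $0$. Then $\Lambda_{F'}$ would have rank $k+2$, which is false. Therefore $S(x,F)=S(y,F)$.

By \eqref{e-jump} this space contains $R_{F'}$. Comparing dimensions we get $S(x,F)=S(x,F')$. So $S(x,F)$ does not change when we move the vertex along the boundary of the face, or when we turn the face around the vertex. Hence it depends neither on $x$ nor on $F$, and it is the required subspace.
\end{proof}

\section{Arbitrary periodic operators of finite range}\label{s-general}

By Remark \ref{r-reduction} we can assume from now on that $\Gamma=\Gamma_g$.

\begin{thm}\label{t-general}
Let $H$ be a periodic operator of range $\ell$ on $\ell^2(\Gamma_g;\C^d)$, with arbitrary magnetic translations. There is a finite set $\cE\subset\R$ such that every compact subset of $\R\setminus\cE$ meets only finitely many gaps of $H$. The number of points of $\cE$ is bounded in terms of $g$, $d$ and $\ell$.

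In particular, $\sigma(H)$ has at most countably many connected components, and its intersection with an interval is never a Cantor set.
\end{thm}

\subsection{Critical energies}\label{ss-critical}
Let $\mathbb F$ be the free group on $a_1,\dots,a_{2g}$, and let $\lambda$ be its representation with $\lambda(a_j)=T_{a_j}$. Then $\lambda(r)=\zeta I$ for some $\zeta\in\T$. Paths starting at $o$ correspond to words. Let $S\subset\mathbb F$ be the set of words that describe shortest paths of length at most $\ell$; note that $S=S^{-1}$. For the path given by $w\in S$, the operator from Subsection \ref{ss-currents} is
\[
B_w=\lambda(w)\iota_oc_w\iota_o^*,\qquad c_w:=\frac{\iota_o^*\lambda(w)^*H\iota_o}{n(o,wo)}\in\C^{d\times d}.
\]
Since $H$ commutes with $\lambda$, we have $c_{w^{-1}}=c_w^*$. Also
\begin{equation}\label{e-Hiota}
H\iota_o=\sum_{w\in S}\lambda(w)\iota_oc_w .
\end{equation}

Let $U$ be a unitary representation of $\mathbb F$, and write $v\cdot B:=U(v)BU(v)^*$. For a word $w=s_1\cdots s_k$ define, as in the Fox calculus,
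\[
D_j(w;B):=\sum_{m:\ s_m=a_j}(s_1\cdots s_{m-1})^{-1}\cdot B\ -\sum_{m:\ s_m=a_j^{-1}}(s_1\cdots s_m)^{-1}\cdot B .
\]
This expression has a geometric meaning. Let $e_j$ be the edge from $o$ to $a_jo$. The words that appear in the two sums represent exactly those translations which make the path $w$ pass through $e_j$. The sign records the direction of the passage.

\begin{defn}
A real number $E$ is \emph{$N$-critical} if there exist a unitary representation $U$ of $\mathbb F$ on $\C^N$, a matrix $\psi\in\C^{N\times d}$ with $\|\psi\|_2=1$, and a Hermitian matrix $\Lambda\in\C^{N\times N}$ such that
\begin{align}
\sum_{w\in S}U(w)\psi c_w&=E\psi,\label{e-c1}\\
\sum_{w\in S}D_j\bigl(w;\,iU(w)\psi c_w\psi^*\bigr)&=D_j(r;\Lambda),\qquad 1\le j\le2g,\label{e-c2}\\
U(r)\Lambda&=\zeta\Lambda .\label{e-c3}
\end{align}
\end{defn}

The matrix $\Lambda$ is a Lagrange multiplier for the relation $r$. Note that the relation is imposed only on the range of $\Lambda$.

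\begin{lemma}\label{l-Sard}
The number of $N$-critical energies is finite, and it is bounded in terms of $g$, $d$, $\ell$ and $N$.
\end{lemma}

\begin{proof}
The tuples $(U,\psi,\Lambda,E)$ from the definition form a real algebraic set. Such a set is a finite union of connected smooth manifolds, and the number of its connected components is bounded in terms of the number of variables and the degrees of the equations, see \cite{BCR}. So it is enough to show that $\dot E=0$ along any smooth curve in this set. Indeed, $E$ then takes finitely many values, and so it is constant on each component.

Put $\beta(w):=-i\dot U(w)U(w)^{-1}$. Then $\beta(vw)=\beta(v)+v\cdot\beta(w)$, and so for every matrix $B$
\begin{equation}\label{e-Fox}
\tr\beta(w)B=\sum_{j}\tr\beta(a_j)D_j(w;B).
\end{equation}
The map $\psi\mapsto\sum_wU(w)\psi c_w$ is self-adjoint with respect to the Hilbert--Schmidt inner product. Differentiating \eqref{e-c1} and pairing the result with $\psi$, we get
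\[
\dot E=\sum_{w\in S}\tr\psi^*\dot U(w)\psi c_w=\sum_{w\in S}\tr\beta(w)\bigl(iU(w)\psi c_w\psi^*\bigr).
\]
By \eqref{e-Fox}, \eqref{e-c2} and \eqref{e-c3} it follows that
\[
\dot E=\tr\beta(r)\Lambda=-i\bar\zeta\,\tr\dot U(r)\Lambda .
\]

Let $Q$ be the orthogonal projection onto $\ker(U(r)-\zeta)$ at a given point of the curve. Since $U(r)$ is unitary, $Q(U(r)-\zeta)=0$. Differentiating \eqref{e-c3} and multiplying by $Q$ on the left, we get $Q\dot U(r)\Lambda=0$. But $\Lambda=Q\Lambda=\Lambda Q$, so $\tr\dot U(r)\Lambda=\tr Q\dot U(r)\Lambda=0$.
\end{proof}

\subsection{Proof of Theorem \ref{t-general}}
Let $k_0$ be the constant from Theorem \ref{t-stream}, and let $\ell':=\max(2\ell,4g)$. Let $N$ be $d+k_0$ times the number of elements of $\mathbb F$ of length at most $\ell'$. We take for $\cE$ the set of $N$-critical energies, which is finite by Lemma \ref{l-Sard}.

Suppose that a compact set $K$ meets infinitely many gaps. By Proposition \ref{p-label} their indices are unbounded. So by Theorem \ref{t-index} there are points $E_n\in K\setminus\sigma(H)$, converging to some $E\in K$, such that the operators $H_n:=H-E_n$ satisfy \eqref{e-blowup}. We need to show that $E\in\cE$.

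Take a directional limit of $H_n$, and put
\[
U(a_j):=\pi(a_j),\qquad \psi:=\Psi\iota_o,\qquad \Lambda:=\Lambda_{F_0}.
\]
Then $U(r)=\zeta I$, so \eqref{e-c3} holds on $\cH$. We have $\Psi\lambda(w)=U(w)\Psi$ and $\Psi(H-E)=0$, so \eqref{e-Hiota} gives \eqref{e-c1}.

Every shortest path is a translate of exactly one shortest path starting at $o$. By the geometric meaning of $D_j$, the left hand side of \eqref{e-c2} therefore equals $\Psi J(\delta_{e_j})\Psi^*$. The translates of the path $r$ are the boundaries of the faces. So the right hand side of \eqref{e-c2} equals $\Lambda_F-\Lambda_{F'}$, where $F$ and $F'$ lie to the left and to the right of $e_j$. Thus \eqref{e-c2} is Theorem \ref{t-stream}(ii).

It remains to pass from $\cH$ to $\C^N$. The space $V_0:=\ran\psi+\ran\Lambda$ has dimension at most $d+k_0$. Let $V_m$ be the sum of the spaces $U(v)V_0$ over all words $v$ of length at most $m$, so that $\dim V_{\ell'}\le N$. The operator $U(a_j)$ maps $V_{\ell'}\cap U(a_j)^{-1}V_{\ell'}$ isometrically into $V_{\ell'}$. Extend this isometry to a unitary operator $U'(a_j)$ on $V_{\ell'}$.

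Then $U'(a_j)^{\pm1}=U(a_j)^{\pm1}$ on $V_{\ell'-1}$. By induction, $U'(v)=U(v)$ on $V_0$ for all words $v$ of length at most $\ell'$. Equations \eqref{e-c1}--\eqref{e-c3} involve only the action of such words on $V_0$, so they remain true for $U'$. Adding a trivial representation we can make the dimension equal to $N$. Therefore $E\in\cE$.

To get the last statement of the theorem, cover $\R\setminus\cE$ by countably many compact intervals. Each of them meets finitely many gaps, and hence finitely many components of $\sigma(H)$. A Cantor set, on the other hand, has uncountably many components. \hfill\qed

\begin{remark*}
The uniform bound on the Green function, on which Theorem \ref{t-Harper} rests, does fail for some periodic operators. For example, the operator $(Hv)(x)=v(xa_1)+v(xa_1^{-1})$ on $\ell^2(\Gamma_g)$ is a direct sum of copies of the adjacency operator of $\Z$. Its Green function is unbounded near $E=\pm2$. So a further argument is needed to decide whether gaps can actually accumulate at a point of $\cE$.
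\end{remark*}

\begin{thebibliography}{99}

\bibitem{AJ} A.~Avila, S.~Jitomirskaya, \emph{The Ten Martini Problem}, Ann. of Math. (2) \textbf{170} (2009), 303--342.

\bibitem{ASS} J.~Avron, R.~Seiler, B.~Simon, \emph{The index of a pair of projections}, J. Funct. Anal. \textbf{120} (1994), 220--237.

\bibitem{BCR} J.~Bochnak, M.~Coste, M.-F.~Roy, \emph{Real algebraic geometry}, Springer, Berlin, 1998.

\bibitem{Bo} C.~Bordenave, \emph{Logarithmic regularity of spectral measures on infinite graphs}, arXiv:2606.03006.

\bibitem{BS} J.~Br\"uning, T.~Sunada, \emph{On the spectrum of gauge-periodic elliptic operators}, Ast\'erisque \textbf{210} (1992), 65--74.

\bibitem{CHMM} A.~L.~Carey, K.~C.~Hannabuss, V.~Mathai, P.~McCann, \emph{Quantum Hall effect on the hyperbolic plane}, Comm. Math. Phys. \textbf{190} (1998), 629--673.

\bibitem{DS} G.~De~Nittis, H.~Schulz-Baldes, \emph{Spectral flows associated to flux tubes}, Ann. Henri Poincar\'e \textbf{17} (2016), 1--35.

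\bibitem{dlH} P.~de~la~Harpe, \emph{Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C. R. Acad. Sci. Paris S\'er. I \textbf{307} (1988), 771--774.

\bibitem{Ho} D.~R.~Hofstadter, \emph{Energy levels and wave functions of Bloch electrons in rational and irrational magnetic fields}, Phys. Rev. B \textbf{14} (1976), 2239--2249.

\bibitem{Jo} P.~Jolissaint, \emph{Rapidly decreasing functions in reduced $C^*$-algebras of groups}, Trans. Amer. Math. Soc. \textbf{317} (1990), 167--196.

\bibitem{Ke} H.~Kesten, \emph{Full Banach mean values on countable groups}, Math. Scand. \textbf{7} (1959), 146--156.

\bibitem{La} R.~B.~Laughlin, \emph{Quantized Hall conductivity in two dimensions}, Phys. Rev. B \textbf{23} (1981), 5632--5633.

\bibitem{LMT} C.~Liaw, R.~T.~W.~Martin, S.~Treil, \emph{Matrix-valued Aleksandrov--Clark measures and Carath\'eodory angular derivatives}, J. Funct. Anal. \textbf{280} (2021), 108830.

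\bibitem{MM} M.~Marcolli, V.~Mathai, \emph{Twisted index theory on good orbifolds, I: noncommutative Bloch theory}, Commun. Contemp. Math. \textbf{1} (1999), 553--587.

\bibitem{Na} A.~Nachmias, \emph{Regular hyperbolic tilings have no $\ell^2$ eigenfunctions}, arXiv:2609.11857.

\bibitem{Se} K.~Seip, \emph{Beurling type density theorems in the unit disk}, Invent. Math. \textbf{113} (1993), 21--39.

\bibitem{Si} B.~Simon, \emph{Trace ideals and their applications}, 2nd ed., Amer. Math. Soc., Providence, RI, 2005.

\bibitem{SUTB} A.~Stegmaier, L.~K.~Upreti, R.~Thomale, I.~Boettcher, \emph{Universality of Hofstadter butterflies on hyperbolic lattices}, Phys. Rev. Lett. \textbf{128} (2022), 166402.

\bibitem{Su} T.~Sunada, \emph{A discrete analogue of periodic magnetic Schr\"odinger operators}, Contemp. Math. \textbf{173} (1994), 283--299.

\end{thebibliography}

\end{document}
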